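\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathbb W}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Abr}{\mathcal A_{\rm br}}
\newcommand{\Acd}{\mathcal A_{\rm cd}}
\newcommand{\Pa}{{\bf P}}
\newcommand{\PB}{{\bf PB}}
\newcommand{\NN}{{\bf N}}
\newcommand{\FM}{{\rm FM}}
\newcommand{\Ran}{{\rm Ran}}
\newcommand{\defo}{{\bf def}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Coc}{Coc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
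\newtheorem{Theorem}{THEOREM}[section]
\newtheorem{Claim}[Theorem]{CLAIM}

\title[Grothendieck-Teichm\"uller group over an arbitrary ring]{Action of the Grothendieck-Teichm\"uller group on the chains of little disks over an arbitrary ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

By the work of V. Drinfeld \cite{D} and D. Bar-Natan \cite{BN}, the Grothendieck-Teichm\"uller group $GT$ acts on parenthesized braids, and its graded version $GRT$ acts on chord diagrams. One obtains actions, up to homotopy, on the chains of the little disks operad $E_2$ and on its homology, the Gerstenhaber operad $e_2$. Over a field of characteristic 0, D. Tamarkin \cite{T} proved that the action is homotopically faithful, and T. Willwacher \cite{W} proved that, together with rescalings, it gives all homotopy automorphisms. B. Fresse \cite{F} and G. Horel \cite{H} found the automorphisms of the rational and of the $p$-complete topological operad; there the coproduct on chains is part of the structure. Horel also showed that the pro-$p$ version $GT_p$ acts faithfully on the $p$-complete suspension spectrum of $E_2$. He left the full automorphism group undetermined, and mentioned the same question for chains modulo $p$.

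We drop the assumption on the ground ring, and we do not ask automorphisms to respect the coproduct. {\em Over every commutative ring $R$ both actions are homotopically faithful, and we compute all homotopy groups of the space of automorphisms of the chain operad.} Besides $GT(R)$ and the rescalings there is one more family of automorphisms. It is trivial over $\Q$ and over $\overline\F_p$, and is $\Z_p$ over $\F_p$. {\em In positive characteristic we also compute the cohomology of the deformation complex of the chain operad in all degrees: only the rescaling survives.} This allows us to pass to spectra and to answer Horel's question: the group is $\Z_p^\times\times(\Z_p\rtimes GT_p)$. In characteristic 0 the higher cohomology is expressed in \cite{W} through Kontsevich's graph complex, and about it we prove nothing new.

From \cite{T} we take the idea of reducing the problem to modules over the commutative operad and showing that their tensor products do not contribute. Claim \ref{sphere} is a variant, for the operad without constants, of a known relation between Quillen and Hochschild cohomology of $E_n$ \cite{HH}. Our use of the Frobenius map is modelled on the vanishing of the cotangent complex of a perfect ring and on M. Mandell's work \cite{M}. Additional components of the kind we find also occur for $E_\infty$-algebras \cite{M} and for affine stacks \cite{To}.

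The theorems are stated in \ref{statements}, after the necessary definitions.

\section{Notations}

$R$ is a commutative ring, $p$ is a prime, and $[n]=\{1,\ldots,n\}$. An operad $P$ has components $P(X)$, where $X$ is a finite set with at least two elements, and compositions $P(X)\times P(Y)\to P((X-\{s\})\sqcup Y)$, written $a\circ b$. Thus there are no constants, and the identity operation is implicit. Weak equivalences and fibrations of operads are componentwise.

$N$ is the nerve of a groupoid. For an abelian group $A$ and a simplicial set $S$, the simplicial group of chains on $S$ with coefficients in $A$ is $A\lin S$. For a simplicial abelian group $V$, we write $C_qV$ for its normalized chains, and $V[i]$ for its tensor product with the reduced part of $\Z\lin{\Delta^i/\partial\Delta^i}$. The results that we quote are collected in the Appendix.

\section{Braids, chord diagrams and the Grothendieck-Teichm\"uller group over a ring}

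\subsection{Modules}\label{modules}
A {\em module} is a contravariant functor $M$ from finite sets and partially defined maps to abelian groups such that $M(X)=0$ for $|X|\le1$. By adjoining a base point we also view $M$ as a functor on finite pointed sets. Tensor products of modules are pointwise.

For $Z=(X-\{s\})\sqcup Y$ let $\pi:Z\to X$ collapse $Y$ to $s$, and let $\rho:Z\to Y$ be the identity on $Y$ and undefined elsewhere. The rule $a\circ b=\pi^*a+\rho^*b$ makes $M$ an operad of sets.

\subsection{Chord diagrams}
Let $U(X)=\bigoplus_wU_w(X)$ be the graded ring with generators $t_{ij}=t_{ji}$ of weight 1, where $i\ne j\in X$, and relations $[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. A partial map $f$ acts by $f^*t_{ij}=\sum_{f(a)=i,\,f(b)=j}t_{ab}$. For $w\geq1$, $U_w$ is a module whose values are finitely generated free abelian groups.

Let $\Pa(X)$ be the groupoid of parenthesized permutations of $X$, with exactly one morphism between any two objects. The objects form the free operad generated by $(12)$. Let $\Acd$ be the operad of $R$-linear categories with the same objects, with $\Mor(x,y)=\prod_wU_w(X)\otimes R$, and with $a\circ b=\pi^*a\cdot\rho^*b$.

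\subsection{Braids}
Let $\PB$ be the operad of groupoids of parenthesized braids. It has the same objects as $\Pa$, and $N\PB$ is a model of $E_2$ \cite{F}. Let $\Abr$ be its $R$-linear span, completed with respect to the augmentation ideals of the pure braid groups.

\subsubsection{Common properties}\label{common}
Let $\A$ be $\Abr$ or $\Acd$.
\begin{enumerate}
\item[(a)] Each $\Mor(x,y)$ has an augmentation $\eps$, a complete filtration $F^w$ with $F^1=\ker\eps$, and a coproduct $\Delta$. Braids are group-like and the $t_{ij}$ are primitive.
\item[(b)] $\gr\Mor(x,y)=U(X)\otimes R$, and both kinds of composition induce those of $\Acd$ on $\gr$ (see \ref{pure}).
\item[(c)] $\Mor((12),(12))=R[[t]]$ and $\Delta f=f(t_1*t_2)$. For braids $1+t$ is the full twist and $a*b=a+b+ab$. For chord diagrams $t=t_{12}$ and $a*b=a+b$.
\end{enumerate}
Let $\A^{(r)}$ be the operad with the same objects whose morphisms are the completed tensor powers $\Mor(x,y)^{\hat\otimes r}$. Applying $\eps$ to all factors but the $j$-th gives $\pr_j:\A^{(r)}\to\A$.

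\subsection{The groups $GT(R)$ and $GRT(R)$}
These are the groups of automorphisms of the filtered operads $\Abr$ and $\Acd$ which fix the objects and preserve $\eps$ and $\Delta$. In characteristic 0 these are the usual definitions. Put $\grt(R)=\ker(GRT(R[h]/h^2)\to GRT(R))$.

Let $k$ be a field of characteristic $p$. The completed group algebra of a finitely generated group over $k$ is the limit of the group algebras of its finite $p$-quotients. So the group-like elements of $\Abr$ form the pro-$p$ completion of $\PB$, and $GT(k)=GT_p$.

\subsection{Twists}\label{twists}
Let $u\in R[[t_1,\ldots,t_r]]$ have constant term 1. It is an automorphism of $(12)$ in $\A^{(r)}$. As the operad of objects is free, $u$ extends uniquely to an equivariant family of automorphisms $u_x$ with $u_{x\circ y}=u_x\circ u_y$. The rule $\Ad_u(a)=u_yau_x^{-1}$, for $a\in\Mor(x,y)$, defines an automorphism of $\A^{(r)}$. We have $\Ad_u\Ad_v=\Ad_{uv}$.

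Now let $r=1$. Put $\W(R)=1+tR[[t]]$ and $\delta u(a,b)=u(a)u(b)/u(a*b)$. An object $x$ is a binary tree. Placing $t$ at one vertex and identities at the others gives commuting endomorphisms $\tau_1,\ldots,\tau_k$ of $x$, one for each vertex, and $u_x=\prod u(\tau_j)$. The element $z=\tau_1*\cdots*\tau_k$ commutes with all morphisms: for braids $1+z$ is the full twist, and for chord diagrams $z=\sum t_{ij}$. If $\omega=\delta u$, then $u_x=\omega_x\,u(z)$, where
$$
\omega_x=\omega(\tau_1,\tau_2)\,\omega(\tau_1*\tau_2,\tau_3)\cdots\omega(\tau_1*\cdots*\tau_{k-1},\tau_k).
$$
Therefore
\begin{equation}\label{ad}
\Ad_u(a)=\omega_y\,a\,\omega_x^{-1}.
\end{equation}
In particular, $\Ad_u$ is the identity if $\delta u=1$.

\subsection{The group $\HH$}\label{H}
Here $a*b=a+b+ab$. Put $\HH(R)=\ker\delta\subset\W(R)$. This is the Cartier dual of the formal multiplicative group, studied in \cite{To}. Let $\Coc(R)$ be the multiplicative group of series $\omega\in R[[a,b]]$ such that
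$$
\omega(a,0)=1,\quad \omega(a,b)=\omega(b,a),\quad \omega(a,b)\omega(a*b,c)=\omega(b,c)\omega(a,b*c).
$$

\begin{Claim}\label{split}
For each $\omega\in\Coc(R)$ there are a faithfully flat extension $R\subset R'$ and $u\in\W(R')$ with $\delta u=\omega$.
\end{Claim}
\begin{proof}
The map $f\mapsto\omega\cdot\Delta f$ is a cocommutative, coassociative and counital coproduct on $R[[t]]$. Let $R'$ be the continuous dual algebra. It has the basis $b_0=1,b_1,\ldots$ dual to the powers of $t$. The definition of its product says that $u=\sum b_it^i$ satisfies $u(a)u(b)=\omega(a,b)u(a*b)$.
\end{proof}

Thus $1\to\HH\to\W\to\Coc\to1$ is an exact sequence of fpqc sheaves. Since $\W$ is the limit of a tower of extensions by $\mathbb G_a$, its torsors over affine schemes are trivial. Hence
$$
H^1(R,\HH)=\Coc(R)/\delta\W(R).
$$
The group $GT(R)$ acts on all these groups through its action on $R[[t]]$. Over $\Q$ we have $\HH=\mathbb G_a$, and over $\F_p$ we have $\HH=\varprojlim\Z/p^n$ \cite[\S2]{To}. So $H^1(R,\HH)=0$ if $\Q\subset R$. For a field $k$ of characteristic $p$,
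$$
\HH(k)=\Z_p,\qquad H^1(k,\HH)=\Hom_{\rm cont}({\rm Gal}(k^{\rm sep}/k),\Z_p),
$$
and $GT_p$ acts on both groups by the cyclotomic character.

\subsection{Nerves}\label{nerves}
As in \cite{T}, define an operad of simplicial $R$-modules by
$$
\NN\A(X)_q=\bigoplus_{x_0,\ldots,x_q}\Mor(x_0,x_1)\hat\otimes\cdots\hat\otimes\Mor(x_{q-1},x_q).
$$
The outer faces apply $\eps$, the inner faces compose, and the degeneracies insert identities. Filter it by total weight.

Let $B_w$ be the part of weight $w$ of the simplicial bar construction $q\mapsto U^{\otimes q}$. For $w\ge1$ it is a simplicial module, and
\begin{equation}\label{bar}
C_qB_w=\bigoplus_{w_1+\cdots+w_q=w,\ w_j\ge1}U_{w_1}\otimes\cdots\otimes U_{w_q}.
\end{equation}
By \ref{common}(b), $\gr_w\NN\A=B_w\otimes R\lin{N\Pa}$.

It is shown in \ref{good} that $R\lin{N\PB}\to\NN\Abr$ is a weak equivalence, and that $\NN\Acd$ is a model of $e_2\otimes R=H_\bullet(E_2;R)$. This gives the actions of $GT(R)$ and $GRT(R)$ mentioned in the introduction.

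\section{Chains of the little disks operad}

\subsection{Definitions}
Let $\Aut(R)$ be the space of homotopy automorphisms of the chain operad $R\lin{E_2}$. It does not matter whether we use complexes or simplicial modules (see \ref{models}). For an operad of complexes $P$, let $\defo(P)$ be the complex of derivations of a cofibrant resolution, graded cohomologically.

The {\em rescaling} by $c\in R^\times$ multiplies $P(X)$ by $c^{|X|-1}$. The {\em infinitesimal rescaling} by $a\in R$ multiplies it by $(|X|-1)a$.

For a connective $E_\infty$-ring spectrum $\Bbbk$, let $\Aut(\Bbbk)$ be the space of automorphisms of the operad of $\Bbbk$-modules $\Bbbk\otimes\Sigma^\infty_+E_2$. Evaluating an automorphism at the point $(12)$ and applying the augmentation gives a map $c:\Aut(\Bbbk)\to GL_1(\Bbbk)$. We write $\Sp$ for the sphere spectrum and $\Sp_p$ for its $p$-completion.

\subsection{Statements}\label{statements}

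\begin{Theorem}\label{main}
For every commutative ring $R$ there is an isomorphism of groups
$$
\pi_0\Aut(R)\cong R^\times\times\big(H^1(R,\HH)\rtimes GT(R)\big),
$$
where $R^\times$ acts by rescalings and $GT(R)$ acts as in \ref{nerves}. Furthermore, $\pi_1\Aut(R)\cong\HH(R)$, and $\pi_j\Aut(R)=0$ for $j\ge2$.
\end{Theorem}

For a separably closed field $k$ of characteristic $p$ we get $k^\times\times GT_p$. For $\F_p$ we get $\F_p^\times\times(\Z_p\rtimes GT_p)$.

The next statement is the theorem of \cite{T} with no hypothesis on the ring.

\begin{Theorem}\label{graded}
For every commutative ring $R$, the group $GRT(R)$ acts faithfully on $e_2\otimes R$ in the homotopy category of operads. The map $\grt(R)\to H^0(\defo(e_2\otimes R))$ is injective.
\end{Theorem}

\begin{Theorem}\label{rigid}
For every commutative ring $R$, the cohomology of $\defo(R\lin{E_2})$ is the direct sum of a copy of $R$ in degree $0$, given by the infinitesimal rescalings, and of a graded $\Q$-vector space. If $R$ is killed by a positive integer, the second summand is zero.
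\end{Theorem}

\begin{Theorem}\label{spectra}
Let $\Bbbk\to R$ be either the reduction $\Sp_p\to\F_p$, or the map $\Bbbk\to\pi_0\Bbbk$ for a connective $E_\infty$-ring each of whose higher homotopy groups has finite exponent. Then
$$
\Aut(\Bbbk)\to GL_1(\Bbbk)\times_{R^\times}\Aut(R)
$$
is an equivalence. In particular,
$$
\pi_0\Aut(\Sp)\cong\pi_0\Aut(\Z),\qquad \pi_0\Aut(\Sp_p)\cong\Z_p^\times\times(\Z_p\rtimes GT_p).
$$
\end{Theorem}

The spaces $\Aut$ do not change if one adds the constant operation to $E_2$; see \ref{lurie}.

\section{Proof of the theorems}

\subsection{Homotopy-theoretical preliminaries}

\subsubsection{A resolution}
Attach free cells of positive dimension to the free operad of objects of $\PB$ so as to obtain a cofibrant simplicial operad $Q$ with a weak equivalence $Q\to N\PB$. This map is bijective on vertices, so the fundamental groupoid of $Q$ is $\PB$. Each $Q_q$ is a free operad on generators which are permuted freely by the symmetric groups.

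Put $\Map(Q,P)=\Hom(Q,P^{\Delta^\bullet})$. This functor of $P$ preserves limits, fibrations, and weak equivalences between fibrant operads.

\subsubsection{Cohomology with coefficients in a module}\label{coh}
A simplicial module $V$ is a simplicial operad by \ref{modules}. Put
$$
H^{i-j}(V)=\pi_j\Map(Q,V[i]).
$$
This is well defined because $\Omega V[i+1]\simeq V[i]$. Surjections of simplicial modules are fibrations, so short exact sequences give long exact sequences. Filtering the normalized complex by degree, we get the following rule:

{\em if $C_\bullet V$ is bounded and $H^{i+q}(C_qV)=0$ for all $q$, then $H^i(V)=0$.}

\subsubsection{Principal maps}
Call a map of simplicial operads $P'\to P$ {\em principal with group $V$} if the simplicial module $V$ acts freely on $P'$ with quotient $P$, and the action $V\times P'\to P'$ is a map of operads. A principal map is a fibration.

\subsection{Two vanishing statements}
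We state them here and prove them in Section \ref{last}.

\begin{Claim}\label{tensor}
Let $M_1,\ldots,M_r$ be modules whose values are finitely generated free abelian groups, and let $A$ be an abelian group. Then $H^i(M_1\otimes\cdots\otimes M_r\otimes A)=0$ for $i<3r-3$.
\end{Claim}

For an $\F_p$-vector space $W$ let $D^mW=(W^{\otimes m})^{S_m}$ be its divided power. Put $\bar B=\bigoplus_{w\ge1}B_w\otimes\F_p$. Applying $D^m$ degreewise, with $m\geq1$, gives a simplicial module $D^m\bar B$ graded by weight.

\begin{Claim}\label{divided}
Let $A$ be an $\F_p$-vector space. If $m\ge2i+6$, then $H^i((D^m\bar B)_w\otimes A)=0$ for every $w$.
\end{Claim}

\subsection{From nerves to groupoids}
Let $\G\subset\A$ be the operad of groupoids formed by all morphisms of augmentation 1. They need not be group-like. A {\em solution in $\A$} is a map of operads $\psi:\PB\to\G$ which is the identity on objects. Solutions in $\A^{(r)}$ are defined in the same way. Let $\NN^1\A\subset\NN\A$ be the simplicial operad of elements of total augmentation 1.

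\begin{Claim}\label{compare}
The map $N\G\to\NN^1\A$ given by $(g_1,\ldots,g_q)\mapsto g_1\otimes\cdots\otimes g_q$ induces a weak equivalence on $\Map(Q,-)$. Both mapping spaces are equivalent to the homotopy quotient of the set of solutions by the action $\psi\mapsto\Ad_u\psi$ of $\W(R)$.
\end{Claim}

\begin{proof}
$\Map(Q,N\G)$ is the nerve of the groupoid of operad maps $\PB\to\G$. Since the operad of objects is free on $(12)$, an isomorphism out of such a map is the same as an arrow out of the image of $(12)$. So every map is isomorphic to a solution, and the isomorphisms between solutions are given by the elements of $\W(R)$. It remains to prove the first assertion.

Let $\mathcal N\subset\NN^1\A$ be the suboperad of elements which lie in a single summand $(x_0,\ldots,x_q)$. It contains the image of $N\G$. Reducing modulo $F^{w+1}$, we write $N\G$, $\mathcal N$ and $\NN^1\A$ as limits of towers. Denote the terms of the first two towers by $N\G_w$ and $\mathcal N_w$. Both start with $N\Pa$.

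The third tower also starts with contractible spaces. The map from the second tower to the third induces on fibres the weak equivalences $B_w\otimes R\to B_w\otimes R\lin{N\Pa}$. Hence $\mathcal N\to\NN^1\A$ is a weak equivalence.

Let $K_w\subset B_w$ be spanned by the tensors with only one factor of positive weight. By \ref{common}(b), the map $N\G_w\to N\G_{w-1}$ is principal with group $K_w\otimes R$, the map $\mathcal N_w\to\mathcal N_{w-1}$ is principal with group $B_w\otimes R$, and $N\G_w\to\mathcal N_w$ is equivariant.

Put $V=(B_w/K_w)\otimes R$. Its normalized complex consists of the terms of (\ref{bar}) with $q\ge2$, tensored with $R$. If $i\le0$ and $q\ge2$, then $i+q<3q-3$. By Claim \ref{tensor} and \ref{coh}, $H^i(V)=0$ for $i\le0$. In other words, $\Map(Q,V)$ is contractible.

Suppose that $N\G_{w-1}\to\mathcal N_{w-1}$ induces a weak equivalence on $\Map(Q,-)$. Then so does the projection to $\mathcal N_w$ from
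$$
P=N\G_{w-1}\times_{\mathcal N_{w-1}}\mathcal N_w.
$$
Every element of $P$ has the form $g+b$ with $g\in N\G_w$ and $b\in B_w\otimes R$, and the class of $b$ in $V$ is well defined. This gives a map of operads $P\to V$ whose fibre over $0$ is $N\G_w$. It is a fibration, because $P\to N\G_{w-1}\times V$ is principal. Since $\Map(Q,V)$ is contractible, $N\G_w\to P$ induces a weak equivalence on $\Map(Q,-)$. This completes the induction on $w$, and we pass to the limit.
\end{proof}

\subsection{Recovering the coproduct}

\begin{Claim}\label{unique}
Let $\psi,\psi'$ be solutions in $\A^{(r)}$ such that $\pr_j\psi=\pr_j\psi'$ for all $j$. There is a unique $\omega\in R[[t_1,\ldots,t_r]]$ such that $\psi'=\Ad_\omega\psi$ and $\pr_j\omega=1$ for all $j$.
\end{Claim}

\begin{proof}
Fix $w\ge1$, and let $M$ be the common kernel of the $\pr_j$ in the weight $w$ part of $U^{\otimes r}\otimes R$. It is a sum of modules $U_{w_1}\otimes\cdots\otimes U_{w_k}\otimes R$ with $k\ge2$ and all $w_j\ge1$. By Claim \ref{tensor}, $H^0(M)=H^1(M)=0$.

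View each $M(X)$ as a groupoid with one object; its nerve is $M(X)[1]$. The vanishing says that every map of operads $\PB\to M$ has the form $(g:x\to y)\mapsto a_y-a_x$ for a unique $a\in M([2])$. Here $a_x$ is obtained from $a_{(12)}=a$ by operadic composition.

If $\psi\equiv\psi'$ modulo $F^w$, then $\psi'-\psi$ modulo $F^{w+1}$ is such a map, by \ref{common}(b). So there is a unique $a\in M([2])$ with $\psi'\equiv\Ad_{1+a}\psi$ modulo $F^{w+1}$. Twisting by $1+a$ does not change the $\pr_j\psi$. Induction on $w$ gives both existence and uniqueness.
\end{proof}

\subsubsection{}
For a solution $\psi$ in $\A$, apply the claim to $\Delta\psi$ and to $\psi\otimes\psi:g\mapsto\psi(g)\otimes\psi(g)$. We get a series $\omega_\psi$ such that
$$
\psi\otimes\psi=\Ad_{\omega_\psi}\Delta\psi,\qquad \omega_\psi(a,0)=\omega_\psi(0,b)=1.
$$
The values of $\psi$ are group-like if and only if $\omega_\psi=1$. By uniqueness, $\omega_\psi$ is symmetric and commutes with extension of scalars. Since $\Delta\Ad_u=\Ad_{\Delta u}\Delta$, uniqueness also gives
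\begin{equation}\label{change}
\omega_{\Ad_u\psi}=\delta u\cdot\omega_\psi .
\end{equation}

Write $\omega=\omega_\psi$. Applying $\Delta\otimes1$ to the definition, we see that $\psi^{\otimes3}$ is the twist of $(\Delta\otimes1)\Delta\psi$ by $\omega(a,b)\omega(a*b,c)$. Applying $1\otimes\Delta$, we see that it is the twist of the same solution by $\omega(b,c)\omega(a,b*c)$. These two series are equal, by Claim \ref{unique} with $r=3$. Thus for braids $\omega_\psi\in\Coc(R)$.

\subsection{Proof of Theorem \ref{main}}

\subsubsection{}
The operad $R\lin Q$ is a cofibrant model of $R\lin{E_2}$. By adjunction and \ref{nerves}, its space of endomorphisms is $\Map(Q,\NN\Abr)$. The homomorphism $c:\pi_0\Aut(R)\to R^\times$ is split by the rescalings, which are central. So it suffices to study the endomorphisms with $c=1$.

These form the space $\Map(Q,\NN^1\Abr)$, because each $Q(X)$ is connected and its vertices are composites of binary ones. This space is described by Claim \ref{compare}. By (\ref{ad}) and (\ref{change}), the stabilizer of any solution is $\HH(R)$. This proves the assertions about $\pi_j$ for $j\ge1$.

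\subsubsection{}
A solution extends uniquely to a filtered endomorphism $\phi$ of $\Abr$ which preserves $\eps$ and fixes the objects. We identify the two. The corresponding endomorphism of the chain operad is $\NN\phi$, so the bijection on $\pi_0$ respects composition.

On $\gr$ we have $\phi(t_{12})=\lambda t_{12}$ for some $\lambda\in R$. Compatibility with the operad structure gives $\phi(t_{ij})=\lambda t_{ij}$ for all $i,j$. Also $\NN\phi$ acts on $H_1$ by $\lambda$. Hence $\phi$ is invertible if and only if $\lambda\in R^\times$, and this holds if and only if $\NN\phi$ is a weak equivalence. Let $E$ be the group of invertible $\phi$. We have shown that
$$
\pi_0\Aut(R)=R^\times\times E/\{\Ad_u:u\in\W(R)\}.
$$

\subsubsection{}
Let $\omega\in\Coc(R)$, and choose $R'$ and $u$ as in Claim \ref{split}. By (\ref{ad}), the automorphism $\Ad_u$ is defined over $R$ and depends only on $\omega$. Denote it by $\iota_\omega\in E$. The same formula shows that $\iota$ is a homomorphism. Computing over $R'$, we find
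$$
\omega_{\iota_\omega\phi}=\omega\cdot\omega_\phi,\qquad \gamma\iota_\omega\gamma^{-1}=\iota_{\gamma(\omega)}\quad\text{for }\gamma\in GT(R).
$$
Since $GT(R)=\{\phi\in E:\omega_\phi=1\}$, every $\phi\in E$ is uniquely of the form $\iota_\omega\gamma$, with $\omega=\omega_\phi$. Thus $E=\Coc(R)\rtimes GT(R)$. Finally, $\Ad_u=\iota_{\delta u}$ for $u\in\W(R)$, and \ref{H} gives the theorem. \qed

\subsection{Proof of Theorem \ref{graded}}
Let $\psi_0$ be the solution in $\Acd$ which sends every braid to $1$. Suppose that $\gamma\in GRT(R)$ acts trivially in the homotopy category. Then $\gamma\psi_0$ and $\psi_0$ give homotopic maps $Q\to\NN^1\Acd$. By Claim \ref{compare}, $\gamma\psi_0=\Ad_u\psi_0$ for some $u$. Both solutions have group-like values, so $\delta u=1$ by (\ref{change}). By (\ref{ad}), $\gamma\psi_0=\psi_0$. Thus $\gamma$ fixes all the morphisms $1\in\Mor(x,y)$.

Let $\gamma(t)=f(t)$. It follows that $\gamma(t_{ij})=f(t_{ij})$ at every object. Doubling a strand gives
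$$
f(t_{13}+t_{23})=f(t_{13})+f(t_{23}).
$$
Since $t_{13}$ and $t_{23}$ generate a free algebra, $f=\lambda t$. The action on $H_1$ shows that $\lambda=1$. So $\gamma=1$.

If $\xi\in\grt(R)$ gives an exact derivation, then the automorphism $1+h\xi$ over $R[h]/h^2$ is homotopic to the identity. By the first part, $\xi=0$. \qed

\subsection{Proof of Theorem \ref{rigid}}

\subsubsection{Derivations as sections}\label{sections}
Put $S=N\PB$, and write $\bar x\in S$ for the image of a simplex $x\in Q$. For an abelian group $A$, make $Q\times A\lin S[i]$ an operad by
\begin{equation}\label{semi}
(x,v)\circ(y,v')=(x\circ y,\ v\circ\bar y+\bar x\circ v').
\end{equation}
A section of its projection to $Q$ is the same as a derivation. For $A=R$, the group $\pi_j$ of the space of sections is therefore $H^{i-j}(\defo(R\lin{E_2}))$.

Over a simplex $x$ we have $A\lin S=A\bar x\oplus\ker\eps$, and this splitting is compatible with (\ref{semi}). So the space of sections is a product of two factors. By \ref{lurie}, evaluation at $(12)$ identifies the first factor with $A[i]$. It accounts for the infinitesimal rescalings. Denote $\pi_j$ of the second factor by $T^{i-j}(A)$. These groups are additive in $A$ and have long exact sequences.

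\begin{Claim}\label{frob}
If $A$ is an $\F_p$-vector space, then $T^\bullet(A)=0$.
\end{Claim}

\begin{proof}
For $x\in Q(X)_q$ let $S_x$ be the set of $q$-simplices of $S(X)$ with the same vertices as $\bar x$. It is pointed by $\bar x$. Let $I_x$ be the kernel of the augmentation on $\F_p\lin{S_x}$. It is filtered by weight as in \ref{nerves}, and $\gr I_x=\bar B(X)_q$. Put
$$
V^m_x=\varprojlim_w D^m(I_x/F^w)\otimes A.
$$

Faces, degeneracies, relabellings, and the operations $-\circ\bar y$ and $\bar x\circ-$ are pointed maps between the sets $S_x$, and they preserve the filtrations. Applying $D^m$ to these maps and using (\ref{semi}), we assemble the groups $V^m_x$ into a simplicial operad $V^m$ over $Q$. Let $V^m[i]$ be its fibrewise shift.

Filter $V^m$ by total weight. The associated graded is $D^m\bar B\otimes A$, as one sees by splitting the filtration of the finite-dimensional space $I_x/F^w$. By \ref{common}(b), the operations $-\circ\bar y$ and $\bar x\circ-$ induce $\pi^*$ and $\rho^*$ on it. Thus $V^m[i]\to Q$ is the limit of a tower of principal maps with groups $((D^m\bar B)_w\otimes A)[i]$. By Claim \ref{divided}, its space of sections is contractible if $m\ge2i+6$.

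Both $V^1$ and $Q\times\ker\eps$ map to the product of $Q$ with the completion of $\ker\eps$. By \ref{good}, both maps are weak equivalences on the fibres over the vertices of $Q$. So $T^{i-j}(A)$ is $\pi_j$ of the space of sections of $V^1[i]$.

It remains to show that $V^1$ is a fibrewise linear retract of $V^m$ when $m$ is a power of $p$. Define a linear map
$$
\nabla:I_x\to D^mI_x,\qquad \nabla(s-\bar x)=(s-\bar x)^{\otimes m}\quad(s\in S_x).
$$
It is natural for maps of pointed sets. It preserves the filtration, because it is the iterated coproduct followed by the projection $v\mapsto v-\eps(v)\bar x$ in each factor. Hence it induces a map $V^1\to V^m$ of operads over $Q$.

For a finite-dimensional $\F_p$-vector space $W$, the map $\xi\mapsto\xi^m$ from $W^*$ to the symmetric power $S^m(W^*)$ is linear. Its dual is a natural map $D^mW\to W$. It sends $v^{\otimes m}$ to $v$, since $\xi(v)^m=\xi(v)$ in $\F_p$. Taking $W=I_x/F^w$, we obtain a map $V^m\to V^1$ of operads over $Q$ which is left inverse to $\nabla$.

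So the space of sections of $V^1[i]$ is a retract of a contractible space, for every $i$.
\end{proof}

\subsubsection{}\label{finite}
For any $A$, the kernel and the cokernel of $p:A\to A$ are $\F_p$-vector spaces. By the claim and the long exact sequences, every prime acts invertibly on $T^\bullet(A)$. So $T^\bullet(A)$ is a $\Q$-vector space, and it is zero if $A$ has finite exponent. Taking $A=R$ gives the theorem. \qed

\subsection{Proof of Theorem \ref{spectra}}
By adjunction, $\Aut(\Bbbk)$ is a union of components of
$$
\End(\Bbbk)=\Map\big(Q,\Omega^\infty(\Bbbk\otimes\Sigma^\infty_+E_2)\big).
$$
The spaces $E_2(X)$ are homotopy finite, so $\End$ preserves the pullbacks and the limits of towers used below. By Nakayama's lemma, invertibility can be tested after base change to $\pi_0$, along a square-zero extension, or along $\Z_p\to\F_p$. So $\Aut$ preserves these limits as well. The same is true of $GL_1$.

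Call $\Bbbk'\to\Bbbk$ {\em good} if the map
$$
\Aut(\Bbbk')\to GL_1(\Bbbk')\times_{GL_1(\Bbbk)}\Aut(\Bbbk)
$$
is an equivalence. Let $A$ be an $R$-module of finite exponent and let $n\geq1$. The fibre of $\Aut(R\oplus A[n])\to\Aut(R)$ over the identity is the space of sections from \ref{sections}. By \ref{finite}, the map $c$ identifies it with $A[n]$, which is the fibre of $GL_1(R\oplus A[n])\to R^\times$. Composition with automorphisms defined over $R$ gives the same conclusion over every point. Thus $R\oplus A[n]\to R$ is good. So is its section $R\to R\oplus A[n]$, since the composite of the two maps is the identity.

Each step $\tau_{\le n}\Bbbk\to\tau_{\le n-1}\Bbbk$ of the Postnikov tower is a pullback of $R\to R\oplus A[n+1]$, with $R=\pi_0\Bbbk$ and $A=\pi_n\Bbbk$ \cite[\S7.4.1]{L}. In the same way, $\Z/p^{r+1}\to\Z/p^r$ is a pullback of $R\to R\oplus\F_p[1]$, with $R=\Z/p^r$. All these maps are therefore good. We conclude by composing them and passing to the limit, using that the higher homotopy groups of $\Sp$ and $\Sp_p$ are finite. \qed

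\subsection{Recapitulation}
The four theorems are now reduced to Claims \ref{tensor} and \ref{divided}. These concern only the groups $H^\bullet(M)$ for modules $M$. We shall compute these groups by a complex which is compatible with tensor operations.

\section{Reformulation in terms of the 2-sphere}\label{last}

Let $S^2_\bullet=\Delta^2/\partial\Delta^2$. It is a simplicial finite pointed set, so a module $M$ gives a cosimplicial abelian group $M(S^2_\bullet)$. This is T. Pirashvili's higher Hochschild complex \cite{P2}. It vanishes in cosimplicial degrees $0$ and $1$.

\begin{Claim}\label{sphere}
For every module $M$ and every $i\in\Z$ we have $H^i(M)\cong H^{i+3}(M(S^2_\bullet))$.
\end{Claim}

\subsection{Reduction to a topological statement}

\subsubsection{}
For an operad of sets $P$, the functor which sends $M$ to the group of operad maps $P\to M$ is represented by a module $LP$. For $P=Q_q$ this functor is a product of evaluation functors, so $LQ_q$ is projective. By the Dold-Kan correspondence, $H^i(M)=H^i\Hom(LQ,M)$.

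For a finite pointed set $Y$, the functor $M\mapsto M(Y)$ is represented by a projective module $L_Y$. We must show that the complexes of projective modules $LQ[3]$ and $L_{S^2_\bullet}$ are quasi-isomorphic.

\subsubsection{}
Let $\hat M(n)$ be the quotient of $M([n])$ by the images of the maps $\rho^*:M(Y)\to M([n])$ for $Y\subsetneq[n]$. The functor $M\mapsto\hat M$ is an equivalence between modules and contravariant functors on the category of the sets $[n]$, $n\ge2$, and surjections. This is Pirashvili's Dold-Kan type theorem \cite{P1}; see also \cite[\S6]{T}.

For $n\geq2$ and an abelian group $A$, let $J_nA(X)$ be the group of $A$-valued functions on the set of non-constant maps $[n]\to X$. Extending functions by zero to all partial maps makes $J_nA$ a module. We have
$$
\Hom(M,J_nA)=\Hom(\hat M(n),A),
$$
where $\theta:\hat M(n)\to A$ corresponds to the map $a\mapsto(f\mapsto\theta(f^*a))$. In particular, $\hat L_Y(n)$ is the reduced free abelian group on the pointed set $Y^{\wedge n}/Y$, where $Y$ is embedded diagonally.

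\subsubsection{}
For $a\in J_nA(X)$ and $b\in J_nA(Y)$, the operadic composition is
$$
(a\circ b)(f)=\begin{cases}b(f)&\text{if }f([n])\subset Y,\\ a(\pi f)&\text{otherwise.}\end{cases}
$$
This formula does not use addition. So it defines an operad $J_nA$ for any set, simplicial set or space $A$.

The functor $J_n$ has a left adjoint $Z_n$. Explicitly, $Z_nP$ consists of the pairs $(x,f)$, with $x\in P(X)$ and $f:[n]\to X$ non-constant, modulo relabelling and the relations
$$
(x\circ y,f)\sim(y,f)\ \text{ if }f([n])\subset Y,\qquad (x\circ y,f)\sim(x,\pi f)\ \text{ otherwise}.
$$
Surjections act by composition with $f$. Comparing adjunctions gives $\widehat{LP}(n)=\Z\lin{Z_nP}$.

Claim \ref{sphere} thus reduces to constructing a chain of weak equivalences, natural for surjections, between
\begin{equation}\label{top}
S^3\wedge|Z_nQ|_+\qquad\text{and}\qquad (S^2)^{\wedge n}/S^2 .
\end{equation}

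\subsection{Computation of $Z_nQ$}

\subsubsection{}
Let $G\approx\RR^3$ be the group of translations and positive dilations of the plane. Let $Y_n$ be the compact space of maps $y:[n]\to\RR^2$ whose image has diameter 1 and has its bounding coordinate rectangle centred at $0$. The space of non-constant maps $[n]\to\RR^2$ is $G\times Y_n$. Passing to one-point compactifications, we get
$$
(S^2)^{\wedge n}/S^2=S^3\wedge(Y_n)_+ .
$$
This is natural for surjections, because the normalization depends only on the image of $y$.

\subsubsection{}
The functor $J_n$ preserves fibrations and trivial fibrations, and commutes with taking the singular complex. Hence $Z_n$ preserves weak equivalences between cofibrant operads, and commutes with realization. The Fulton-MacPherson operad $\FM$ is a cofibrant model of $E_2$ (see \ref{fm}). A weak equivalence $|Q|\to\FM$ therefore gives natural weak equivalences $|Z_nQ|\to Z_n\FM$. It remains to compare $Z_n\FM$ with $Y_n$.

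\subsubsection{}
Let $\Ran_k$ be the space of subsets of $S^2=\RR^2\cup\{\infty\}$ which consist of $\infty$ and at most $k$ other points, with the Hausdorff metric. Put $\Ran=\varinjlim\Ran_k$.

This space is weakly contractible, by the argument of \cite[3.4.1]{BD}. It is path connected, and union is a multiplication with unit $\{\infty\}$, so union induces the group law on homotopy groups. Since $T\cup T=T$, every element of these groups is idempotent.

\begin{Claim}
$Z_n\FM\cong\{(y,T)\in Y_n\times\Ran:\ y([n])\subset T\}$.
\end{Claim}

\begin{proof}
As an operad of sets, $\FM$ is free on the configurations of distinct points modulo $G$. So $Z_n\FM$ is the set of pairs consisting of a finite subset of $\RR^2$ and a non-constant map from $[n]$ to it, modulo $G$. Normalizing the map and adding $\infty$ to the subset gives a bijection $\sigma$ onto the set in the statement.

A general point $x\in\FM(X)$ is a tree with a configuration at each vertex. Let $v$ be the vertex farthest from the root such that all of $f([n])$ lies above $v$. By the relations in $Z_n$, the point $\sigma(x,f)$ is computed from the configuration at $v$ alone.

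Let configurations $x_j$ of distinct points converge to $x$, and normalize them so that $x_jf\in Y_n$. The set $f([n])$ meets at least two branches at $v$, so this is the scale of $v$. Hence the points above $v$ converge to the points of the normalized configuration at $v$, and all other points tend to $\infty$. Thus $\sigma(x_j,f)\to\sigma(x,f)$. Configurations of distinct points are dense in $\FM(X)$, and the spaces involved are metrizable. So $\sigma$ is continuous.

The set of pairs with $T\in\Ran_k$ is Hausdorff. It is the image of the compact space of pairs $(x,f)$ with $x\in\FM([l])$ and $l\le k$. So $\sigma^{-1}$ is continuous on it for each $k$, hence everywhere.
\end{proof}

\subsubsection{}
The map $(y,T)\mapsto(y,T\cup y([n]))$ is a retraction of $Y_n\times\Ran$ onto $Z_n\FM$ over $Y_n$. Hence $Z_n\FM\to Y_n$ is a retract of a weak equivalence, and is itself a weak equivalence. It is natural for surjections. This connects the spaces (\ref{top}) and proves Claim \ref{sphere}. \qed

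\subsection{Proof of Claim \ref{tensor}}
A module has no cohomology in negative degrees. By Claim \ref{sphere}, the complex $M_j(S^2_\bullet)\otimes A'$ is therefore exact in degrees less than 3, for every abelian group $A'$.

The complex $M_j(S^2_\bullet)$ consists of finitely generated free groups, so it is a direct sum of shifts of complexes $\Z$ and $\Z\xrightarrow{d}\Z$. Taking for $A'$ the prime fields, we see that every summand which is nonzero in some degree less than 3 is contractible. So $M_j(S^2_\bullet)$ is homotopy equivalent to a complex concentrated in degrees $\ge3$.

By the Eilenberg-Zilber theorem, $(M_1\otimes\cdots\otimes M_r\otimes A)(S^2_\bullet)$ is then exact in degrees less than $3r$. Apply Claim \ref{sphere} again. \qed

\subsection{Proof of Claim \ref{divided}}

\subsubsection{First estimate}\label{first}
{\em Let $W$ be a cosimplicial $\F_p$-vector space which vanishes in degrees $0$ and $1$, and let $m\ge1$. Then $H^j(D^mW)=0$ for $j\le m$.}

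We use the dual Koszul complex, which is exact and natural:
$$
0\to D^mW\to D^{m-1}W\otimes\Lambda^1W\to\cdots\to\Lambda^mW\to0 .
$$
By induction, $D^{m-k}W$ has cohomology only in degrees $\ge m-k$. The space $\Lambda^kW$ vanishes in degrees $0$ and $1$. By the K\"unneth formula, their tensor product has cohomology only in degrees $\ge m-k+2$. It occupies position $k-1$ in the resolution of $D^mW$, so it contributes only to degrees $\ge m+1$.

\subsubsection{Second estimate}\label{second}
{\em The complex $(C_qD^m\bar B)(S^2_\bullet)$ is exact in degrees less than $2q$.}

For vector spaces $W_1,\ldots,W_q$ consider
$$
D^m\Big(\ker\big(\textstyle\bigotimes_j(\F_p\oplus W_j)\to\F_p\big)\Big).
$$
Let $\Phi(W_1,\ldots,W_q)$ be its quotient by the sum of the $q$ subspaces obtained by replacing one of the $W_j$ by $0$. The functor $\Phi$ vanishes whenever one of its arguments does.

Normalized chains are the quotient by the degenerate elements. Therefore $C_qD^m\bar B=\Phi(\bar U,\ldots,\bar U)$, where $\bar U=\bigoplus_{w\ge1}U_w\otimes\F_p$. In particular, this module lives in weights $\ge q$.

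Put $W=\bar U(S^2_\bullet)$. Our complex is the diagonal of the $q$-fold cosimplicial space $\Phi(W^{s_1},\ldots,W^{s_q})$, which vanishes unless all $s_j\ge2$. By the Eilenberg-Zilber-Cartier theorem, the diagonal has the same cohomology as the total complex. The latter is zero in degrees less than $2q$.

\subsubsection{Conclusion}
The normalized complex of $(D^m\bar B)_w$ is bounded, by \ref{second}. In view of \ref{coh} and Claim \ref{sphere}, it suffices to show that
$$
H^{i+q+3}\big((C_qD^m\bar B)(S^2_\bullet)\big)\otimes A=0\qquad\text{for all }q.
$$
If $q>i+3$, this follows from \ref{second}. If $q\le i+3$, then $i+q+3\le2i+6\le m$. In this case it follows from \ref{first}, since $C_qD^m\bar B$ is a direct summand of $D^m$ applied to the $q$-simplices of $\bar B$. This proves the claim, and with it the theorems. \qed

\section{Appendix}

\subsection{Models}\label{models}
Operads in our sense are the algebras over a coloured operad of sets on which the symmetric groups act freely \cite{BM}. By rectification \cite{PS}, their homotopy theory in simplicial sets, spaces, simplicial $R$-modules or complexes is that of algebras over this coloured operad in the corresponding symmetric monoidal $\infty$-category. For $\Bbbk$-modules we take the latter as the definition.

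In particular, normalized chains identify the mapping spaces between operads of simplicial $R$-modules with those between operads of complexes. The adjunction between $\Bbbk\otimes\Sigma^\infty_+$ and $\Omega^\infty$ passes to operads.

\subsection{Pure braid groups}

\subsubsection{}\label{pure}
Let $G_n$ be the pure braid group on $n$ strands. We use the following classical facts \cite{A,FR,K,Pa}.
\begin{enumerate}
\item[-] The associated graded ring of $\Z[G_n]$ for the augmentation ideal is $U([n])$, the class of a standard generator minus 1 being $t_{ij}$.
\item[-] $U([n])$ is the enveloping algebra of a graded Lie ring $\mathfrak t_n$. The latter is the semidirect product of $\mathfrak t_{n-1}$ and the free Lie ring on $t_{1n},\ldots,t_{n-1,n}$.
\item[-] The ring $H^\bullet(G_n;\Z)$ is generated in degree 1. It is a free abelian group with Poincar\'e polynomial $\prod_{j<n}(1+jT)$.
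\end{enumerate}
Property \ref{common}(b) follows, since conjugation acts trivially on $\gr$ and cabling acts on generators by $\pi^*$ and $\rho^*$.

In the Hochschild-Serre spectral sequence of the semidirect product, the weight equals the total degree, by induction on $n$. So it degenerates. Hence $B_w([n])$ has homology only in degree $w$, and this homology is free, of the same rank as $H^w(G_n;\Z)$.

\subsubsection{Completion}\label{good}
{\em For every abelian group $A$, the map from $A\lin{NG_n}$ to its completion $\varprojlim(\Z\lin{NG_n}/F^w)\otimes A$ is a weak equivalence.}

Let $C$ be the differential graded algebra of integral cochains on $NG_n$ which vanish on some $F^w$. Its filtration has graded pieces dual to the $B_w$. The spectral sequence degenerates, because its first page lies on the diagonal, while its differentials raise the degree and lower the weight. So $H^\bullet(C)$ is free, with the same ranks as $H^\bullet(G_n;\Z)$.

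The ring map $H^\bullet(C)\to H^\bullet(G_n;\Z)$ is onto in degree 1, hence onto, hence bijective. Thus $C$ and $\Z\lin{NG_n}$ are complexes of free groups whose homology groups are finitely generated, free and dual to each other. The completion is $\Hom(C,A)$, and the assertion follows.

The inclusion of $G_n$ in $\PB([n])$ as the automorphism group of an object induces a weak equivalence on chains. It also does so on completed chains, as one sees on $\gr$. So the assertion holds for $N\PB$ too.

Finally, $\NN\Acd\to\prod_wB_w\otimes R$ is a weak equivalence of operads. In the normalized chains of the target, the cycles of weight $w$ and top degree $w$ form a quasi-isomorphic suboperad with zero differential. It is the homology of $\gr\NN\Abr$, which by the above is $H_\bullet(E_2;R)$.

\subsection{Units and constant coefficients}\label{lurie}
We use Lurie's theorem \cite[5.4.4.5]{L}. In a symmetric monoidal $\infty$-category, unital $E_2$-algebras are equivalent to those non-unital ones which have a unit up to homotopy, with the morphisms preserving it. For the comparison of simplicial operads with Lurie's model see \cite{HHM}.

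Let $K$ be a simplicial abelian group. Let $\underline K$ be the operad with all components equal to $K$ and with $a\circ b=a+b$. {\em Then evaluation at $(12)$ is an equivalence $\Map(Q,\underline K)\to K$.}

Indeed, $\underline K$ is the endomorphism operad of the unit object of the symmetric monoidal $\infty$-groupoid $BK$. So $\Map(Q,\underline K)$ is the fibre of the forgetful map from non-unital $E_2$-algebras in $BK$ to $BK$. Every such algebra has a unit up to homotopy, namely the inverse of its multiplication, and all morphisms preserve it. The unital algebras form an $\infty$-groupoid with an initial object, which is contractible. Hence the fibre is $\Omega BK=K$. An element $a\in K$ gives, by transport of structure, the map $x\mapsto\pm(|X|-1)a$, whose value at $(12)$ is $\pm a$.

The same theorem applies to the monoidal envelope of $\Omega^\infty(\Bbbk\otimes\Sigma^\infty_+E_2)$ with constants included; compare \cite{HKK}. An endomorphism with invertible $c$ has the homotopy unit $c^{-1}$, so it extends over the constants, uniquely up to contractible choice. This justifies the remark after Theorem \ref{spectra}.

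\subsection{The Fulton-MacPherson operad}\label{fm}
$\FM(X)$ is a compact manifold with corners whose interior is the space of injections $X\to\RR^2$ modulo $G$. Its points are rooted trees with leaves $X$, together with a configuration modulo $G$ of the incoming edges at each vertex. Composition is grafting.

A sequence of configurations converges to such a point exactly when the following holds for each vertex $v$: after a suitable translation and dilation, every point above $v$ converges to the position of its branch at $v$. The points not above $v$ then tend to infinity.

The boundary of $\FM(X)$ consists of the composite operations, and the symmetric groups act freely. The operad $\FM$ is cofibrant and weakly equivalent to the little disks operad \cite{S}.

\end{document}
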